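\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
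\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PO}{\operatorname{PO}}

\title{Integral Hyperbolic Lattices with a Prescribed Subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let \(K/k\) be a quadratic extension of totally real number fields with
\(k\ne\Q\), and let \(f\) be an admissible form of signature \((n,1)\) over
\(k\). The group \(\SO(f,\oo_K)\) is a lattice in
\(\SO(n,1)\times\SO(n,1)\), and it is not discrete in either factor. We prove
that every convex cocompact subgroup which grows faster than its Galois
conjugate is virtually contained in a subgroup of \(\SO(f,\oo_K)\) that is a
cocompact lattice in the first factor. The proof tiles the given
infinite-volume manifold by polyhedra defined over \(k\), using an arithmetic
form of Brehm's folding theorem. It then closes up the faces of the tiling,
starting with the smallest. As an application, in every dimension \(n\ge4\)
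there are closed hyperbolic \(n\)-manifolds whose adjoint traces are algebraic
integers and generate a field with a complex place.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The problem and the result}

In high dimensions, the standard way to obtain a nonarithmetic hyperbolic
lattice is to cut arithmetic manifolds along totally geodesic hypersurfaces
and reglue them, following Gromov and Piatetski-Shapiro \cite{GPS}. Emery and
Mila showed that all such lattices are \emph{pseudo-arithmetic}, and hence have
totally real trace field. They asked whether this holds for every lattice in
\(\PO(n,1)\), \(n>3\) \cite{EM}. Kolpakov answered in the negative with three
noncompact Coxeter polytopes in \(\HH^4\) \cite{Kolpakov}.

Behind that question lies a broader one: which discrete groups occur inside
hyperbolic lattices? For a convex cocompact subgroup of an arithmetic
hyperbolic lattice there is nothing to prove. We treat subgroups of an
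arithmetic group with two noncompact factors, and we find the hyperbolic
lattice inside that same arithmetic group.

Throughout, \(k\ne\Q\) is a totally real number field and
\(K=k(\sqrt d)\subset\R\) is a totally real quadratic extension, with ring of
integers \(\oo_K\) and Galois involution \(\sigma\). The form \(f\) on
\(k^{n+1}\) is \emph{admissible}: it has signature \((n,1)\), and it is
positive definite under every other embedding of \(k\).

\begin{theorem}[Main theorem]
\label{thm:main}
Let \(n\ge2\), and let \(H<\SO^+(f,\oo_K)\) be an infinite convex cocompact
group of isometries of \(\HH^n\). Suppose that
\begin{equation}
 \|h^\sigma\|/\|h\|\longrightarrow0\qquad\text{as }h\to\infty\text{ in }H.
\label{eq:domination}
\end{equation}
Then there is a torsion-free subgroup \(\Lambda<\SO^+(f,\oo_K)\) which is a
cocompact lattice in \(\SO^+(n,1)\) and contains a finite-index subgroup
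of \(H\).
\end{theorem}

Condition \eqref{eq:domination} holds whenever \(H^\sigma\) is bounded. The
following corollary uses only that case.

\begin{corollary}[Manifold form]
\label{cor:manifolds}
Let \(n\ge4\). Let \(\delta\in K\) be negative under \(\sigma\) and positive
under every other embedding of \(K\). Then there is a closed orientable
hyperbolic \(n\)-manifold whose adjoint traces are algebraic integers and whose
adjoint trace field is \(K(\sqrt\delta)\). This field has a complex place, so
the manifold is not pseudo-arithmetic.
\end{corollary}

For example, one may take \(k=\Q(\sqrt2)\), \(K=k(\sqrt3)\) and
\(\delta=1+\sqrt3+\sqrt6\).

The corollary was suggested by the polytopes of \cite{Kolpakov}. Their facets
\(1,\dots,4\) generate a cocompact arithmetic group of a hyperplane, defined
over \(\Q(\sqrt5)\). Their facets \(1,\dots,5\) span a form that is Lorentzian
at both places of that field. Theorem~\ref{thm:main} produces a closed
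hypersurface of this kind in every dimension.

The closest earlier constructions known to us are the following.
Kolpakov--Riolo--Slavich embed certain gluings of arithmetic pieces as
hypersurfaces \cite{KRS}. De Gaay Fortman glues arithmetic orbifolds with
corners \cite{dGF}. Mila computes the trace fields of gluings \cite{Mila}, and
Douba arranges integral traces for certain hybrids \cite{Douba}. Here the
subgroup \(H\) is not assumed to split, or to contain any hypersurface group.

The method has definite limits. It gives no cusped manifolds, it replaces
\(H\) by a finite-index subgroup, and it does not realize arbitrary number
fields. See also Remark~\ref{rem:sharp}.

\subsection{Definitions and conventions}

\paragraph{Groups.}
We also write \(f\) for the associated bilinear form, and \(\R^{n,1}\) for
\((\R^{n+1},f)\). The superscript \(+\) marks the subgroup preserving the
future cone, and \(\|\cdot\|\) is any matrix norm. A discrete group is
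\emph{convex cocompact} if it acts cocompactly on a nonempty closed convex set.
We fix a torsion-free finite-index subgroup \(\Gamma<\SO^+(f,\oo_K)\) such that
\(\Gamma^\sigma\) also preserves the future cone. It is residually finite. We
assume \(H<\Gamma\), and we freely replace \(H\) by finite-index subgroups.

\paragraph{The doubled space.}
Regard \(V=K^{n+1}\) as a vector space over \(k\). The map
\(x\mapsto(x,x^\sigma)\) identifies \(V\otimes_k\R\) with
\[
 W=\R^{n,1}\oplus\R^{n,1}.
\]
A vector, subspace, polytope or closed polyhedral cone in \(W\) is
\emph{rational} if it is defined over \(k\) with respect to \(V\). For
\(a=(a_1,a_2)\) and \(b=(b_1,b_2)\) put
\[
 Q(a,b)=f(a_2,b_2)-f(a_1,b_1).
\]
The form \(Q/\sqrt d\) is rational, \(\Gamma\)-invariant, and of signature
\((n+1,n+1)\). The word \emph{null} and the symbol \(a^\perp\), applied in
\(W\), refer to \(Q\). A vector \(a\in W\) is \emph{future} if both components
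are nonzero and lie in the closed future cone. It is \emph{timelike} if both
lie in the open future cone. For a union of cones \(\cA\subset W\), we write
\(B(\cA)\) for the set of its future rays.

\paragraph{Trace fields.}
The \emph{adjoint trace field} of a lattice is generated over \(\Q\) by the
numbers \(\tr\Ad\gamma\). It is totally real if the lattice is
pseudo-arithmetic \cite{EM}. We need nothing else about pseudo-arithmeticity.

\subsection{The construction in one paragraph}

A maximal rational null subspace of \(W\) is a \(k\)-form of the quadratic
space \(K^{n+1}\), so it carries an arithmetic hyperbolic lattice. It is also
the graph of an isometry of \(\HH^n\). We construct an \(H\)-equivariant
piecewise isometry of \(\HH^n\) whose graph is a union of rational cones in
such subspaces. This tiles \(H\backslash\HH^n\) by polyhedra, each rational for
its own \(k\)-form. We then cut off the ends of an unbounded face and replace
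them by the complement of a compact core in a closed arithmetic manifold. That
complement fills all the ends of the core at once, so all those ends must occur
equally often. We arrange this beforehand by adding finitely many auxiliary
tiled copies of \(\HH^n\).

\subsection{Sources and status of the ingredients}

The proof uses no computation. The theorems it imports are stated in
Section~\ref{sec:register}. Several ideas are borrowed.

\begin{enumerate}[label=\textbf{L\arabic*.},leftmargin=3em]
\item The folding move in Lemma~\ref{lem:move} is a homogeneous form of the one
  used by Brehm \cite{Brehm} and Akopyan--Tarasov \cite{AT}. What matters here
  is that it preserves rationality. For equivariant Lipschitz extension between
  hyperbolic spaces, and its relation to conditions like
  \eqref{eq:domination}, see Gu\'eritaud--Kassel \cite{GK}.
\item Identity \eqref{eq:gram} is a version of the Brianchon--Gram relation.
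\item The surgery of Section~\ref{sec:closing} is modelled on the removal of
  Baas--Sullivan singularities \cite{Baas}. Matching pieces in finite covers by
  means of retractions and counting equations follows Haglund--Wise \cite{HW}
  and Agol \cite{Agol}.
\item The last step in the proof of Corollary~\ref{cor:manifolds} is the gluing
  of \cite{GPS}.
\end{enumerate}

\section{Preliminaries}

\subsection{Kleinian manifolds and joins}

A \emph{Kleinian manifold} is a compact manifold, possibly disconnected, with
charts in the closed ball \(\overline{\HH}{}^m\) and isometric transition maps.
Its boundary points are called \emph{ideal}. For \(m=0\) the ball is a point
and has no boundary.

Every ideal point has a half-space neighbourhood, so the interior is complete.
The interior of a component is therefore \(A\backslash\HH^m\) for a discrete
group \(A\), with domain of discontinuity \(\Omega_A\). The boundary charts
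extend this identification to an open embedding in
\(A\backslash(\HH^m\cup\Omega_A)\), which is onto by compactness. Thus
connected Kleinian manifolds correspond to torsion-free convex cocompact
groups. In particular, \emph{a path in a Kleinian manifold whose development is
closed is itself closed}.

Let \(Y\) be a Kleinian manifold, or a compact codimension-zero piece of one.
Let \(\cE\) be a finite union of Euclidean cones with a common apex. The
\emph{join} \(Y*\cE\) is obtained from \(Y\times\{e\in\cE:|e|\le1\}\) by
collapsing the second factor over each ideal point of \(Y\). It contains \(Y\)
as the set \(e=0\). The formula \((y,e)\mapsto y+e\), with \(y\) on the unit
hyperboloid, identifies \(\overline{\HH}{}^m*\R^l\) with
\(\overline{\HH}{}^{m+l}\). Hence, if \(Y\) is the Kleinian manifold of \(A\),
then \(Y*\R^l\) is the Kleinian manifold of \(A\) acting on
\(\R^{m,1}\oplus\R^l\), trivially on the second summand.

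\subsection{Sheets}

A \emph{sheet} is a rational null subspace of \(W\) of dimension \(n+1\). On a
null subspace the two forms \(f(a_1,b_1)\) and \(f(a_2,b_2)\) agree, and we
call their common value \(f(a,b)\).

\begin{lemma}[Rational null subspaces]
\label{lem:sheets}
Every rational null subspace \(U\) lies in a sheet, and \(f\) is nondegenerate
on \(U\). Every sheet is the graph of a linear isometry of \(\R^{n,1}\). Every
future vector of a rational cone \(P\subset U\) is a limit of timelike vectors
of \(P\).
\end{lemma}

\begin{proof}
The subspace \(k^{n+1}\subset V\) spans a sheet, so \(U\) lies in a sheet by
Witt's theorem. The form \(f\) takes values in \(k\) on \(U\cap V\). It is
anisotropic on \(V\), because \(k\ne\Q\) and so \(f\) is definite at some
place. Hence it is nondegenerate on \(U\).

If \(x\) and \(\sqrt d\,x\) both lie in \(U\cap V\), then \(f(x,x)\) and
\(\sqrt d\,f(x,x)\) both lie in \(k\), so \(x=0\). Thus \(U\cap V\) is a
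\(k\)-form of its \(K\)-span. For a sheet this means that both projections to
\(\R^{n,1}\) are isomorphisms, and they preserve \(f\).

Finally, let \(a\in P\) be future, and let \(F\) be the face of \(P\) having
\(a\) in its relative interior. The span of \(F\) is nondegenerate and contains
\(a\), so \(f\) has a negative direction on it. The isometry of a sheet
containing it preserves the future cone. Thus \(a\) is a limit of timelike
vectors of \(F\).
\end{proof}

A rational null subspace \(U\) is \emph{Lorentzian} if it contains a future
vector. Then \(B(U)\) is a closed hyperbolic ball of dimension \(\dim U-1\).
Let \(\Gamma_U\) consist of the elements of \(\Gamma\) which preserve \(U\) and
fix pointwise the \(f\)-orthogonal complement of \(U\cap V\) in \(K^{n+1}\).
This is an arithmetic group of the admissible \(k\)-space \(U\cap V\). By
Input~E1 it is a cocompact lattice for \(B(U)\).

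For Lorentzian \(U\subset U'\), let \(E(U,U')\) be the \(f\)-orthogonal
complement of \(U\) in \(U'\). It is a Euclidean space fixed pointwise by
\(\Gamma_U\), and \(\Gamma_U<\Gamma_{U'}\).

\subsection{The growth condition}

Let \(D\subset\R^{n,1}\) be the open cone of vectors \(x\) such that
\(f(x,\xi)<0\) for every future-pointing \(\xi\) representing a limit point of
\(H\). The rays of \(D\) on which \(f\le0\) are exactly the points of
\(\HH^n\cup\Omega_H\). The next lemma is the only place where
\eqref{eq:domination} is used.

\begin{lemma}[Positivity at large distance]
\label{lem:far}
Let \(\cK\subset D\times\R^{n,1}\) be compact. For all but finitely many
\(h\in H\), one has \(Q(a,hb)>0\) for all \(a,b\in\cK\).
\end{lemma}

\begin{proof}
Every sequence \(h_j\to\infty\) has a subsequence along which \(h_j/\|h_j\|\)
converges to a map \(x\mapsto-f(x,\eta)\xi\), where \(\xi\) and \(\eta\) are
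future-pointing and represent limit points. By \eqref{eq:domination},
\[
 Q(a,h_jb)/\|h_j\|\longrightarrow f(a_1,\xi)f(b_1,\eta)
\]
uniformly on \(\cK\times\cK\). The limit is positive.
\end{proof}

\section{Origamis and the balancing identity}

\subsection{The folding move}

\begin{definition}
A subset of \(W\) is \emph{short} if \(Q(a,a)=0\) and \(Q(a,b)\ge0\) for all
its elements \(a,b\). An \emph{origami} is a finite union of rational cones
which is maximal among short sets.
\end{definition}

For unit timelike vectors, \(Q(a,b)\ge0\) says that the distance from \(a_2\)
to \(b_2\) is at most the distance from \(a_1\) to \(b_1\). A convex cone in a
short set spans a null subspace. By bilinearity, a union of cones in null
subspaces is short as soon as the set of their generators is short.

Choose an orthogonal splitting \(W=W_-\oplus W_+\) into a negative and a
positive definite subspace, and give these their Euclidean inner products. On
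a short set, \(Q(a-b,a-b)\le0\). So a short set is the graph of a
norm-preserving \(1\)-Lipschitz map \(\varphi\) from a subset of \(W_-\) to
\(W_+\). Call a short finite union of rational cones \emph{total} if
\(\varphi\) is defined on all of \(W_-\). A total set is an origami, and every
sheet is total.

For a nonzero rational null vector \(a\), put
\begin{align*}
 Z_a\cO&=(\cO\cap a^\perp)+\R a,\\
 F_a\cO&=\{p\in\cO:Q(p,a)\ge0\}\ \cup\ \bigl((\cO\cap a^\perp)+\R_{\ge0}\,a\bigr).
\end{align*}

\begin{lemma}[Folding]
\label{lem:move}
If \(\cO\) is total, then so are \(Z_a\cO\) and \(F_a\cO\). Every line in
\(Z_a\cO\) parallel to \(a\) meets \(\cO\) in a nonempty closed interval,
possibly unbounded.
\end{lemma}

\begin{proof}
Both sets are finite unions of rational cones, and both are short by
bilinearity. Write \(a=\alpha+\beta\) with \(\alpha\in W_-\) and
\(\beta\in W_+\), so that \(|\alpha|=|\beta|\). For \(x\in W_-\) put
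\[
 g(x)=Q(x+\varphi(x),a)=\langle\varphi(x),\beta\rangle-\langle x,\alpha\rangle .
\]
By the Cauchy--Schwarz inequality, \(t\mapsto g(x+t\alpha)\) is nonincreasing.
On an interval where it is constant, the equality case shows that the graph of
\(\varphi\) is parallel to \(a\).

This function has a zero. Suppose that it were negative for all \(t\). For
\(t\ll0\), the points of \(\cO\) over \(x+t\alpha\) lie in a single cone \(P\).
This cone also contains the point over \(-\alpha\), and \(g\) is linear on its
projection. Hence \(g(-\alpha)\le0\). But
\(g(-\alpha)=\langle\varphi(-\alpha),\beta\rangle+|\alpha|^2\), so
\(\varphi(-\alpha)=-\beta\). Then \(-a\in P\) and \(P\subset a^\perp\), a
contradiction. Replacing \(a\) by \(-a\) excludes a function that is always
positive.

The zeros thus form a nonempty closed interval, over which \(\cO\) is parallel
to \(a\). So \(Z_a\cO\) covers the line \(x+\R\alpha\). The first part of
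\(F_a\cO\) covers this line up to the right end of the interval, and the second
part covers it from the left end onward.
\end{proof}

\begin{proposition}[Rational extension]
\label{prop:brehm}
Let \(\{a_1,\dots,a_r\}\) be a short set of nonzero rational vectors, and let
\(L\) be any sheet. Then \(F_{a_r}\cdots F_{a_1}L\) is total and contains every
\(a_i\). Every origami is total, for every choice of splitting.
\end{proposition}

\begin{proof}
The move \(F_a\) adds \(a\) and keeps every \(p\) with \(Q(p,a)\ge0\). This
proves the first assertion. Now let the \(a_i\) be the generators of the cones
of an origami \(\cO\). The union of \(\cO\) and \(F_{a_r}\cdots F_{a_1}L\) is
short. Both sets are maximal, so they are equal.
\end{proof}

\begin{lemma}[Graph property]
\label{lem:graph}
On the future vectors of a short union of rational cones, the projection
\(a\mapsto a_1\) is injective. If an origami \(\cO\) contains a timelike
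vector, this projection induces a homeomorphism
\(B(\cO)\to\overline{\HH}{}^n\).
\end{lemma}

\begin{proof}
Suppose that \(a,b\) are future and \(a_1=b_1\). Then
\(f(a_2,b_2)\ge f(a_2,a_2)=f(b_2,b_2)\). The reverse Cauchy--Schwarz inequality
gives \(a_2=\lambda b_2\) with \(\lambda>0\). By Lemma~\ref{lem:sheets}, a cone
containing \(b\) contains a timelike vector \(p\). Then
\[
 0\le Q(a,p)-Q(b,p)=(\lambda-1)f(b_2,p_2),
\]
so \(\lambda\le1\). By symmetry \(\lambda=1\).

An origami is homeomorphic to \(W_-\). By invariance of domain, its timelike
vectors project onto an open subset of the open future cone. There are finitely
many cones, and each lies in the graph of an isometry. So every nonzero limit
of these projections is the projection of a future vector of \(\cO\). The
second assertion follows by connectedness.
\end{proof}

\subsection{Balanced families}

For \(p\in\cO\), the \emph{germ} \(T_p\cO\) is the set of \(w\in W\) such that
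\(p+\varepsilon w\in\cO\) for all small \(\varepsilon>0\). Such a \(w\)
satisfies \(Q(p,w)=Q(w,w)=0\), so the germ is short. It is total, and hence an
origami.

Define a function \(\mu_\cO\) from \(W\) to the free abelian group on the set
of origamis by
\[
 \mu_\cO(p)=[T_p\cO]\quad(p\in\cO),\qquad\mu_\cO(p)=0\quad(p\notin\cO).
\]
A function with values in this group is \emph{flat} if it is a finite sum of
terms \(m\cdot\one_U\), with \(m\) constant and \(U\) a rational null subspace.
A finite family of origamis, with repetitions allowed, is \emph{balanced} if
the sum of its functions \(\mu_\cO\) is flat.

\begin{proposition}[Balancing]
\label{prop:balance}
Let \(\cO\) be an origami that is invariant under translation by a rational
subspace \(U_0\). Then \(\cO\) belongs to a balanced family of
\(U_0\)-invariant origamis. The subspaces in the flat sum can be taken to
contain \(U_0\).
\end{proposition}

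\begin{proof}
Extend \(F_{\pm a}\) and \(Z_a\) linearly to the free abelian group. We first
prove two identities, valid for any origami \(\cO'\):
\begin{align}
 \mu_{F_a\cO'}+\mu_{F_{-a}\cO'}
   &=\mu_{\cO'}+\mu_{Z_a\cO'}
     +\one_{a^\perp}\cdot(F_a+F_{-a}-Z_a-1)\,\mu_{\cO'},
\label{eq:switch}\\
 \mu_{Z_a\cO'}(p)
   &=\one_{a^\perp}(p)\int_\R Z_a\,\mu_{\cO'}(p+ta)\,d\chi(t).
\label{eq:push}
\end{align}
Here \(\int d\chi\) is the additive functional on step functions which gives
the value \(1\) to every nonempty closed interval, bounded or not.

For \(p\in\cO'\cap a^\perp\) we have
\begin{equation}
 T_p(F_{\pm a}\cO')=F_{\pm a}(T_p\cO'),\qquad T_p(Z_a\cO')=Z_a(T_p\cO').
\label{eq:commute}
\end{equation}
Indeed, each right side is contained in the left side, and both are origamis.
This proves \eqref{eq:switch} at such \(p\). If \(Q(p,a)\ne0\), then near \(p\)
one of the sets \(F_{\pm a}\cO'\) agrees with \(\cO'\), while the other one and
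\(Z_a\cO'\) are empty. If \(p\in Z_a\cO'\setminus\cO'\), then by
Lemma~\ref{lem:move} exactly one of the sets \(F_{\pm a}\cO'\) contains \(p\).
Its germ at \(p\) lies in the germ of \(Z_a\cO'\), so the two are equal. At all
remaining points both sides of \eqref{eq:switch} vanish.

For \(p\in Z_a\cO'\), the integrand in \eqref{eq:push} is supported on a
nonempty closed interval. There it equals \([T_pZ_a\cO']\), by
\eqref{eq:commute} and the invariance of \(Z_a\cO'\) under \(\R a\). For other
\(p\), both sides vanish. This proves \eqref{eq:push}.

We also have
\[
 \one_{a^\perp}(p)\int_\R\one_U(p+ta)\,d\chi(t)=\one_{(U\cap a^\perp)+\R a}(p).
\]
So the two identities show that a balanced family stays balanced when every
member \(\cO'\) is replaced by the pair \(F_a\cO'\), \(F_{-a}\cO'\).

Start with a single sheet \(L\supset U_0\). It is balanced because
\(\mu_L=[L]\cdot\one_L\). Apply the replacement for each of the generators
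\(a_1,\dots,a_r\) of the cones of \(\cO\). The resulting family contains
\(F_{a_r}\cdots F_{a_1}L=\cO\). Since \(\cO\) is short and contains \(U_0\), we
have \(U_0\subset a_i^\perp\). Hence every move preserves \(U_0\)-invariance,
and every subspace that arises contains \(U_0\).
\end{proof}

\section{An equivariant origami}

\subsection{Construction}

\begin{proposition}[Equivariant folding]
\label{prop:equivariant}
After replacing \(H\) by a finite-index subgroup, there is a short set \(\cA\)
which is the union of finitely many \(H\)-orbits of rational cones and has the
following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Away from \(0\), each cone meets only finitely many others, and meets
  none of its own translates by \(H\setminus\{1\}\).
\item Projection gives an equivariant homeomorphism
  \(B(\cA)\to\HH^n\cup\Omega_H\), and the images of the cones form a locally
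  finite family.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a timelike vector \(c\in k^{n+1}\subset W\). By Lemma~\ref{lem:far} and
residual finiteness, we may assume that \(Hc\) is short. Choose a compact
subset \(\cK_1\subset D\) of the closed future cone which contains \(c_1\) and
whose \(H\)-translates meet every ray of \(\HH^n\cup\Omega_H\). Put
\[
 \cK=\{a\in W:\ a_1\in\cK_1,\ a_2\text{ lies in the closed future cone},\
       Q(a,c)\ge0\}.
\]
The last condition bounds \(-f(a_2,c_2)\), so \(\cK\) is compact. Let \(\cK'\)
be a compact neighbourhood of \(\cK\) in \(D\times\R^{n,1}\). By
Lemma~\ref{lem:far}, the set
\[
 S=\{h\in H: Q(a,hb)\le0\text{ for some }a,b\in\cK'\}
\]
is finite. Choose a normal finite-index subgroup \(H'<H\) with
\(H'\cap S=\{1\}\).

For each \(g\in H\) we define a finite set \(\cP_g\) of rational polytopes in
\(g\cK'\), with \(\cP_{hg}=h\cP_g\) for \(h\in H'\). We proceed one coset at a
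time. At every stage, the union of \(Hc\) and the polytopes already defined
will be short.

Let \(g\) represent a new coset. For \(g'\in gS\), collect the vector \(g'c\),
and also the vertices of the polytopes in \(\cP_{g'}\) if that set is already
defined. By Proposition~\ref{prop:brehm}, these finitely many vectors lie in an
origami \(\cO\). Since \(gc\in\cO\), Lemma~\ref{lem:graph} shows that
\(\cO\cap g\cK\) projects onto \(g\cK_1\). Cover this compact set by finitely
many intersections of cones of \(\cO\) with rational boxes contained in
\(g\cK'\). These polytopes form \(\cP_g\).

The new vertices pair nonnegatively with each other and with the collected
vectors, since all of them lie in \(\cO\). They pair positively with all of
\(g'\cK'\) when \(g'\notin gS\). This includes \(g'=hg\) for
\(h\in H'\setminus\{1\}\). So the enlarged \(H'\)-invariant union is short.

Let \(\cA\) be the union of the cones over all the polytopes, and replace \(H\)
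by \(H'\). Cones from \(\cP_g\) and \(\cP_{g'}\) can share a ray only if
\(g'\in gS\), which gives (i). The future rays of each cone project onto a
compact subset of \(\HH^n\cup\Omega_H\), where \(H\) acts properly. This gives
local finiteness. The projection is onto by construction and injective by
Lemma~\ref{lem:graph}. Its inverse is continuous by local finiteness.
\end{proof}

For \(p\in\cA\setminus\{0\}\), define \(T_p\cA\) as the union of the germs of
the finitely many cones containing \(p\). Order representatives of the orbits
of cones, and remove from each one the translates of its predecessors. By (i),
this gives a fundamental set for \(H\) on \(\cA\setminus\{0\}\). Cut this set
by the defining hyperplanes of all the cones that meet the representatives. We
obtain an \(H\)-invariant partition of \(\cA\setminus\{0\}\) into \emph{cells},
with finitely many orbits. Each cell \(P\) is the relative interior of a
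rational cone. The germ \(T_p\cA\) is the same set \(\cO_P\) for all
\(p\in P\), and it is invariant under the span of \(P\).

From now on we consider only the cells containing a future vector. By
Lemma~\ref{lem:sheets}, such a cell contains a timelike vector \(p\). By (ii),
the short set \(\cO_P\) is the sum of \(\R p\) and the graph of a map from the
\(f\)-orthogonal complement of \(p_1\) to that of \(p_2\). It is therefore
total for the splitting in which \(W_-\) is spanned by the first of these
complements and \((0,p_2)\). So \(\cO_P\) is an origami, and \(\mu_\cA\) is
defined on future vectors.

\subsection{Auxiliary components}

\begin{proposition}[Global balance]
\label{prop:global}
There are origamis \(\cO_1,\dots,\cO_r\), each invariant under translation by a
Lorentzian subspace, such that on timelike vectors the function
\[
 \mu=\mu_\cA+\sum_{h\in H}\sum_{i=1}^r\mu_{h\cO_i}
\]
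is a pointwise finite sum of flat functions.
\end{proposition}

\begin{proof}
Fix a timelike vector \(x\). Suppose that a short set is invariant under
translation by a line spanned by a timelike vector \(u\). If its translate by
\(h\) contains \(x\), then \(Q(x,hu)=0\). By Lemma~\ref{lem:far} this happens
for only finitely many \(h\). So all the sums below are finite at \(x\).

For a cell \(P\), let \(N_P\) be the set of rays \(p\in B(\overline P)\) such
that \(p+\varepsilon x\in P\) for all small \(\varepsilon>0\). We claim that
\begin{equation}
 \chi_c(N_P)=\one_P(x),
\label{eq:gram}
\end{equation}
where \(\chi_c\) is the Euler characteristic of Input~E4. Let \(U\) be the span
of \(P\). If \(x\notin U\), then \(N_P\) is empty. Otherwise we work in the
Klein model of \(B(U)\). If \(x\in P\), then \(N_P=B(\overline P)\), which is
compact, convex and nonempty. If \(x\notin P\), then \(x\notin N_P\), and each
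half-line from \(x\) meets \(N_P\) in a half-open interval or in the empty set.
This proves \eqref{eq:gram}.

For \(p\in B(\cA)\) and small \(\varepsilon>0\),
\[
 \mu_{T_p\cA}(x)=\mu_\cA(p+\varepsilon x)=\sum_P[\cO_P]\,\one_{N_P}(p).
\]
Integrate over \(p\) with respect to \(\chi_c\) and use \eqref{eq:gram}. The
result is
\begin{equation}
 \sum_P c_P\,\mu_{\cO_P}(x)=\mu_\cA(x),\qquad c_P=\chi_c(B(P)).
\label{eq:local}
\end{equation}

Now take one cell \(P\) from each orbit. If \(c_P<0\), put \(|c_P|\) copies of
\(\cO_P\) in the list of origamis. They cancel the term of \(P\) in
\eqref{eq:local}. If \(c_P>0\), complete \(\cO_P\) to a balanced family by
Proposition~\ref{prop:balance}, with \(U_0\) the span of \(P\). Put \(c_P\)
copies of each of the other members in the list. They turn the term of \(P\)
into a flat function.
\end{proof}

\section{Closing up the strata}
\label{sec:closing}

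\subsection{The family of subspaces}

Let \(U,U'\) be Lorentzian. By Lemma~\ref{lem:far}, \(Q(U,hU')=0\) for only
finitely many \(h\in H\). Hence, in a family of Lorentzian subspaces consisting
of finitely many \(H\)-orbits, each member contains finitely many members and
is contained in finitely many.

Write each \(\cO_i\) as a union of rational cones, and translate these
presentations by \(H\). Consider finite intersections of cones of \(\cA\), and
finite intersections of cones of a single \(h\cO_i\). Let \(\cU_0\) consist of
the Lorentzian subspaces spanned by faces of these intersections. It has
finitely many orbits.

Obtain \(\cU_{j+1}\) from \(\cU_j\) by adding every Lorentzian intersection of
members that lie in a common member of \(\cU_0\). Each \(\cU_j\) has finitely
many orbits. For \(j\ge1\), a subspace that is new in \(\cU_{j+1}\) is properly
contained in one that is new in \(\cU_j\). So the process stops, at a family
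\(\cU\). It has the following property: if \(U_1,U_2\in\cU\) lie in a common
member and \(U_1\cap U_2\) is Lorentzian, then \(U_1\cap U_2\in\cU\).

We keep \(\cU\), \(\cA\) and the indexed family \((h\cO_i)\), and pass once
more to a normal finite-index subgroup of \(H\). We may then assume that
\(Q(U,hU)\ne0\) for all \(U\in\cU\) and \(h\ne1\). Thus \(H\) acts freely on
\(\cU\), and no member contains two distinct members of one orbit.

For \(U\in\cU\), choose a finite-index subgroup \(\Gamma'_U<\Gamma_U\) as in
Input~E2, equivariantly under \(H\). Put
\[
 \Gamma^*_U=\bigcap_{U\subset U'\in\cU}\Gamma'_{U'}.
\]
This subgroup has finite index in \(\Gamma_U\), its convex cocompact subgroups
are virtual retracts, and \(\Gamma^*_U<\Gamma^*_{U'}\) whenever
\(U\subset U'\).

The \emph{normal cone} \(\cE_U\) is obtained by gluing the spaces \(E(U,U')\),
for \(U\subset U'\in\cU\), along their inclusions. Its natural map to \(W\)
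need not be injective. A \emph{normal origami} is a finite union
\(s\subset\cE_U\) of rational cones which maps injectively to \(W\), and for
which \(U+s\) is an origami. By Lemma~\ref{lem:graph} and \(U\)-invariance, the
first projection identifies \(s\) with a Euclidean space of dimension
\(n+1-\dim U\).

The origami \(U+s\) determines \(s\). Indeed, a dense set of its points lie in
only one rational null subspace, namely a sheet, and the normal components of
these points have unique preimages in \(\cE_U\).

\subsection{Configurations}

A \emph{configuration} consists of groups \(A_U\) and a map \(\psi\) satisfying
conditions (C1)--(C4) below.

\begin{enumerate}[label=\textup{(C\arabic*)},leftmargin=3em,series=config]
\item For each \(U\in\cU\), the group \(A_U<\Gamma^*_U\) is convex cocompact on
  \(B(U)\), with Kleinian manifold \(Y_U\), and \(A_{hU}=hA_Uh^{-1}\). If
  \(U\subset U'\), then \(A_U<A_{U'}\) and the inclusion of balls induces an
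  embedding \(Y_U\subset Y_{U'}\). Inside \(Y_{U'}\), the intersection
  \(Y_{U_1}\cap Y_{U_2}\) equals \(Y_{U_1\cap U_2}\) if \(U_1\cap U_2\) is
  Lorentzian, and is empty otherwise.
\end{enumerate}

Glue the \(Y_U\) along these embeddings. Every point then lies in a smallest
\(Y_U\), and we call \(U\) its \emph{type}. Let \(Y_U^\circ\) be the set of
points of type \(U\). The group \(H\) acts freely on the glued space. The
quotient \(X\) is compact, and every \(Y_U\) embeds in it.

For \(U\subset U'\), the natural map from \(Y_U*E(U,U')\) to \(Y_{U'}\) is
defined near \(Y_U\). It is a local isomorphism and is injective on \(Y_U\).
Hence each compact subset of \(Y_U^\circ\) has a neighbourhood in \(X\) that is
canonically identified with a neighbourhood in \(Y_U*\cE_U\).

\begin{enumerate}[resume*=config]
\item For each \(U\), the fundamental group of the component of \(X\)
  containing \(Y_U\) retracts onto \(\pi_1Y_U=A_U\).
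\item The map \(\psi:T\to X\) is continuous, and \(T\) is a Kleinian
  \(n\)-manifold. If \(\psi(t)\in Y_U^\circ\), there is a normal origami
  \(s_t\subset\cE_U\) such that \(\psi\) maps a neighbourhood of \(t\)
  isomorphically onto a neighbourhood of \(\psi(t)\) in the Kleinian manifold
  \(Y_U*s_t\).
\item For each \(U\) and \(s\), the number of \(t\in\psi^{-1}(y)\) with
  \(s_t=s\) is the same for all \(y\in Y_U^\circ\).
\end{enumerate}

Condition (C3) has two consequences. First,
\(\psi^{-1}(Y_U^\circ)\to Y_U^\circ\) is a proper local homeomorphism, hence a
finite covering, and \(s_t\) is locally constant on it. So (C4) only compares
different components of \(Y_U^\circ\). Second, \(T\) has local maps to the
balls \(B(U+s_t)\), well defined up to \(H\) and the groups \(A_U\). Their
first projections form an atlas with transition maps in \(\Gamma\). Thus
\emph{the holonomy of \(T\) lies in \(\Gamma\)}.

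\begin{lemma}[Initial configuration]
\label{lem:initial}
There is a configuration in which one component of \(T\) has holonomy
group \(H\).
\end{lemma}

\begin{proof}
Take \(A_U=1\), so that \(Y_U=B(U)\). Then (C1) and (C2) hold. Let \(T\) be the
quotient by \(H\) of the disjoint union of \(B(\cA)\) and the balls
\(B(\cO)\), where \(\cO\) runs through the indexed auxiliary family. It is a
Kleinian manifold by Lemma~\ref{lem:graph} and
Proposition~\ref{prop:equivariant}.

Map the future rays of each cone to the ball of its span. These maps agree on
overlaps, because \(\cU\) contains the spans of the intersections. So they
define a continuous map \(\psi\).

Let \(P_1,\dots,P_l\) be the cones of one component that contain a future
vector \(p\). Let \(F\) be the face of \(\bigcap P_j\) having \(p\) in its
relative interior. The type \(U\) of \(\psi(p)\) lies in the span of \(F\).
Hence \(T_pP_j=U+s_j\) for a rational cone \(s_j\subset\cE_U\). The union of
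the \(s_j\) maps injectively to \(W\), because \(\cU\) contains the spans of
the \(P_i\cap P_j\). It is therefore a normal origami, and (C3) holds.

The timelike vectors \(x\in U\) that lie in no smaller rational subspace are
dense in \(Y_U^\circ\). It suffices to check (C4) at these. Any rational
subspace containing \(x\) contains \(U\). So the glued space has only one point
over the ray of \(x\), and the number in (C4) is the coefficient of \([U+s]\)
in \(\mu(x)\). For the same reason, a flat function takes the same value at all
such \(x\). Now (C4) follows from Proposition~\ref{prop:global}.
\end{proof}

\subsection{The surgery}

\begin{proposition}[Closing one stratum]
\label{prop:surgery}
Suppose that some \(Y_U\) in a configuration has nonempty boundary. Then there
is a configuration with fewer orbits of such \(U\). The holonomy group of each
component of the old manifold \(T\) is virtually contained in that of a
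component of the new one.
\end{proposition}

\begin{proof}
Choose \(U\) minimal with \(\partial Y_U\ne\emptyset\). Write \(Y=Y_U\),
\(A=A_U\), \(\cE=\cE_U\) and \(\Sigma=\partial Y\). By minimality,
\(\Sigma\subset Y^\circ\). For each \(s\), let \(\Sigma_s\) be the set of
\(t\in\psi^{-1}(\Sigma)\) with \(s_t=s\). By (C4), the covering
\(\Sigma_s\to\Sigma\) has the same degree \(m_s\) over every component.

\smallskip
\emph{Step 1: a cover of \(Y\) that trivializes every \(\Sigma_s\).}
Fix \(y\in\Sigma\). The codimension-one submanifolds \(Y_{U'}\subset Y\) lift
to a locally finite \(A\)-invariant family of hyperplanes. Removing subspaces
of higher codimension does not disconnect a chamber of this family. So the
image of \(\pi_1(Y^\circ,y)\) in \(A\) is the stabilizer \(A_R\) of a
chamber \(R\).

Choose a closed convex set that meets \(R\) and on which \(A\) acts
cocompactly. The chambers are locally finite, so \(A_R\) acts cocompactly on
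the intersection of this set with the closure of \(R\). Thus \(A_R\) is convex
cocompact.

Consider a loop in \(Y^\circ\) that is trivial in \(A\). Each of its lifts to
\(T\) has closed development, and is therefore closed. Hence the monodromy
action of \(\pi_1(Y^\circ,y)\) on \(\psi^{-1}(y)\) factors through \(A_R\). Its
kernel \(A'\) has finite index in \(A_R\), so it is convex cocompact, and it is
separable by Input~E2. Consequently some normal finite-index subgroup
\(\widehat A<A\) satisfies \(\widehat A\cap A_R<A'\). Since \(\Sigma\) has
finitely many components, one \(\widehat A\) serves for all of them.

Let \(\widehat Y\to Y\) be the corresponding cover, with boundary
\(\widehat\Sigma\). By construction, the pullback of \(\Sigma_s\) to
\(\widehat\Sigma\) is a trivial covering of degree \(m_s\).

\smallskip
\emph{Step 2: a cover of \(T\).}
By (C2), the cover \(\widehat Y\to Y\) extends to a cover of \(X\) of constant
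degree \([A:\widehat A]\). Replace \(T\) by the pullback of this cover. This
multiplies all the numbers in (C4) by \([A:\widehat A]\), so we still have a
configuration. The part of \(\psi^{-1}(\Sigma)\) with label \(s\) now consists
of \(m_s\) copies of \(\widehat\Sigma\).

Let \(C\subset Y^\circ\) be a closed collar of \(\Sigma\), with inner boundary
\(S\), and let \(\widehat C\) be its preimage in \(\widehat Y\). As \(C\)
shrinks, the sets \(C*\cE\) form a neighbourhood basis of \(\Sigma\) in \(X\).
Along each copy of \(\widehat\Sigma\), the local inverses of \(\psi\) given by
(C3) fit together to an embedding of a neighbourhood of \(\widehat\Sigma\) in
\(\widehat Y*s\). By compactness of \(T\), we may take \(C\) so small that
\begin{equation}
 \psi^{-1}(C*\cE)=\bigsqcup_s\ \bigl(m_s\text{ copies of }\widehat C*s\bigr),
\label{eq:collar}
\end{equation}
with \(\psi\) the natural map on each copy. We also require the same
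description on a slightly larger collar.

\smallskip
\emph{Step 3: the filling.}
Let \(Y^-\) be the closure of \(Y\setminus C\). By Inputs~E2 and~E3, there is a
finite-index subgroup \(G<\Gamma^*_U\) containing \(A\), with a retraction
\(\rho:G\to A\), such that \(Y^-\) embeds in the closed hyperbolic manifold
\(M\) of \(G\). Let \(N\) be the closure of \(M\setminus Y^-\), so that
\(\partial N=S\). Let \(\widehat N\) be the preimage of \(N\) in the cover of
\(M\) defined by \(\rho^{-1}(\widehat A)\). Over \(Y^-\) that cover agrees with
\(\widehat Y\). So \(\partial\widehat N\) is the inner boundary of
\(\widehat C\).

Make the following replacements:
\[
\begin{array}{lll}
 \text{in }X: & C*\cE & \text{by }\ N*\cE,\\[2pt]
 \text{in }Y_{U'},\text{ for }U'\supset U:\ & C*E(U,U') & \text{by }\ N*E(U,U'),\\[2pt]
 \text{in }T: & \text{each }\widehat C*s & \text{by }\ \widehat N*s.
\end{array}
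\]
The second line is the restriction of the first, and it is carried to the
translates \(hU'\) by \(H\). This is consistent because no member of \(\cU\)
contains two translates of \(U\). Extend \(\psi\) by the natural maps
\(\widehat N*s\to N*\cE\).

\smallskip
\emph{Step 4: verification.}
The manifolds \(Y\) and \(M\) agree near \(Y^-\). So the new \(Y_{U'}\) and the
new \(T\) are Kleinian manifolds. For \(U'\supset U\), the new \(Y_{U'}\) is
connected, because every component of \(N\) meets \(S\). Its group is
\(\langle A_{U'},G\rangle<\Gamma^*_{U'}\). The remaining assertions of (C1)
hold on the unchanged part. They hold on \(N*\cE\) because they hold for the
spaces \(E(U,U')\).

The join \(C*\cE\) is the mapping cylinder of the projection \(S*\cE\to S\),
which is a homotopy equivalence. So deleting its interior does not change the
homotopy type of \(X\). The same is true of \(Y_{U'}\) and of \(T\), and for
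\(T\) this proves the assertion about holonomy groups. Up to homotopy, the new
\(X\) is the union of the old one and \(M\) along \(Y^-\). By van Kampen's
theorem, the fundamental group \(\Pi\) of the affected component becomes
\(\Pi*_AG\). Likewise \(A_{U'}\) becomes \(A_{U'}*_AG\) for \(U'\supset U\).

If \(U'\supset U\), the old retraction \(\Pi\to A_{U'}\) is the identity on
\(A\), so it extends by the identity on \(G\). If \(U'\) contains no translate
of \(U\), then \(Y_{U'}\) is unchanged. When it lies in the affected component,
we precompose its old retraction with the retraction \(\Pi*_AG\to\Pi\) given by
\(\rho\). This proves (C2).

Finally, let \((y,e)\in N*\cE\), and choose \(y_0\in S\). A local isometry of
\(M\) taking \(y\) to \(y_0\) identifies the map \(\psi\) over a neighbourhood
of \((y,e)\) with the map \(\psi\) over a neighbourhood of \((y_0,e)\). It does
not move the normal coordinate, so it preserves types and normal origamis. Near
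\((y_0,e)\) the new map is isomorphic to the old one. Hence (C3) and (C4) are
inherited from the old configuration.

The new \(Y_U\) is the closed manifold \(M\). Every \(Y_{U'}\) that was changed
had nonempty boundary before. So the number of orbits with nonempty boundary
has decreased.
\end{proof}

\section{Proofs of the main theorem and its corollary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start from Lemma~\ref{lem:initial} and apply Proposition~\ref{prop:surgery}
until every \(Y_U\) is closed. By (C3), \(\psi\) takes ideal points to ideal
points, so \(T\) is now a closed hyperbolic \(n\)-manifold. Its holonomy lies
in \(\Gamma\). The holonomy group \(\Lambda\) of one of its components contains
a finite-index subgroup of \(H\).
\end{proof}

\begin{remark}
\label{rem:sharp}
The second projections of the charts of \(T\) define a piecewise isometry of
\(\HH^n\) that intertwines \(\gamma\) with \(\gamma^\sigma\) for all
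\(\gamma\in\Lambda\). This map is \(1\)-Lipschitz, so
\(\|\gamma^\sigma\|/\|\gamma\|\) is bounded on \(\Lambda\). The construction
therefore cannot apply to a group on which the ratio in \eqref{eq:domination}
is unbounded.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:manifolds}]
\emph{A hypersurface.}
The form \(f\perp\langle-\delta\rangle\) has at least five variables and is
indefinite at every place of \(K\) at infinity. By Input~E5 it is isotropic.
Since \(f\) is anisotropic, there is \(v\in K^{n+1}\) with \(f(v,v)=\delta\).
After multiplying \(\delta\) by a square, we may take \(v\) integral.

Let \(V_0\) be the \(f\)-orthogonal complement of \(v\) in \(K^{n+1}\). Since
\(\delta^\sigma<0\), it is positive definite under \(\sigma\), and so it is
admissible over \(K\). Hence the stabilizer \(H=\Gamma_v\) acts cocompactly on
the hyperplane \(\Pi_v\subset\HH^n\) orthogonal to \(v\), and \(H^\sigma\) is
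bounded. Theorem~\ref{thm:main} gives a cocompact lattice \(\Lambda<\Gamma\)
such that \(\Lambda_v\) acts cocompactly on \(\Pi_v\).

\smallskip
\emph{A second manifold.}
Put \(F=K(\sqrt\delta)\) and
\[
 V'=V_0\oplus K\cdot\frac{v}{\sqrt\delta}\ \subset\ F^{n+1}.
\]
This is an admissible quadratic space over \(K\). Its stabilizer \(\Lambda'\)
in \(\SO^+(f,\oo_F)\) is an arithmetic subgroup of \(\SO(V')\), and hence a
cocompact lattice. It contains \(\Lambda_v\).

In each of the two lattices, the elements \(\gamma\) with
\(\gamma\Pi_v\cap\Pi_v\ne\emptyset\) form finitely many double cosets of the
stabilizer of \(v\). The condition \(\gamma v\equiv v\pmod m\) depends only on
the double coset. So for a large integer \(m\), among these elements it holds
only when \(\gamma v=v\). Replace both lattices by their principal congruence
subgroups of level \(m\). They are now torsion-free, and \(\Pi_v\) projects to
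an embedded two-sided hypersurface in each quotient. We still have
\(\Lambda_v<\Lambda'_v\), with finite index. By Input~E2, we may shrink
\(\Lambda'\) until \(\Lambda'_v=\Lambda_v\).

\smallskip
\emph{The gluing.}
Cut both quotients along \(\Lambda_v\backslash\Pi_v\). Glue the positive side
of each to the negative side of the other by the identity. The result is a
closed hyperbolic manifold with transition maps in \(\SO^+(f,\oo_F)\). Let
\(\Delta\) be the holonomy group of one component, based on a gluing
hypersurface. Its adjoint traces lie in \(\oo_F\). It contains the groups
\(\Delta_1<\Lambda\) and \(\Delta_2<\Lambda'\) of the two adjacent pieces. Both
are Zariski dense in \(\SO(f)\), by Input~E6.

\smallskip
\emph{The trace field.}
Let \(\iota:F\to\C\) be an embedding that fixes all the adjoint traces of
\(\Delta\). We must show that \(\iota\) is the identity. If it were nontrivial
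on \(K\), then \(\iota(\Lambda_v)\) would be bounded. But the adjoint traces of
\(\Lambda_v\) are unbounded. So \(\iota\) fixes \(K\).

Suppose that \(\iota(\sqrt\delta)=-\sqrt\delta\). Then \(\iota\) fixes
\(\Delta_1\) pointwise. It acts on \(V'\) as the reflection \(r\) in \(\Pi_v\),
so it acts on \(\Delta_2\) as conjugation by \(r\). Hence
\[
 \tr\Ad(\gamma_1\gamma_2)=\tr\Ad(\gamma_1r\gamma_2r)
\]
on \(\Delta_1\times\Delta_2\), and by Zariski density on
\(\SO(f)\times\SO(f)\). Take \(\gamma_1=\gamma_2^{-1}\), with
\(\gamma_1\Pi_v\) at positive distance from \(\Pi_v\). The left side is
\(\dim\SO(f)\). The right side is the adjoint trace of a nontrivial hyperbolic
translation, which is strictly larger. This is a contradiction.

So the adjoint trace field is \(F\). It has a complex place over \(\sigma\),
and Input~E7 completes the proof.
\end{proof}

\section{External-input register}
\label{sec:register}

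\begin{description}[style=nextline]
\item[E1: Cocompactness.]
Let a quadratic space of signature \((m,1)\) be admissible over a totally real
field other than \(\Q\). Then its arithmetic groups act properly and
cocompactly on \(\HH^m\) \cite{BHC}.

\item[E2: Virtual retractions.]
A group as in E1 has a finite-index subgroup \(\Gamma'\) such that every convex
cocompact subgroup of \(\Gamma'\) is a retract of a finite-index subgroup of
\(\Gamma'\) \cite{BHW,HW}. For \(m\le1\) this is trivial. Consequently every
convex cocompact subgroup of the original group is \emph{separable}, that is,
an intersection of finite-index subgroups.

\item[E3: Scott's criterion.]
Let \(G\) be a torsion-free discrete group of isometries of \(\HH^m\), and let
\(A<G\) be separable. Every compact subset of \(A\backslash\HH^m\) embeds in
\(G'\backslash\HH^m\) for some finite-index subgroup \(G'<G\) containing \(A\)
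\cite{Scott}.

\item[E4: Euler characteristic.]
There is a finitely additive integer-valued function \(\chi_c\) on
semialgebraic sets which equals \((-1)^j\) on an open \(j\)-cell. It equals
\(1\) on a nonempty compact convex set. It vanishes on the domain of a
semialgebraic map if it vanishes on every fibre \cite[Chapter~4]{vdD}.

\item[E5: Hasse--Minkowski.]
A nondegenerate quadratic form in at least five variables over a number field
is isotropic if it is indefinite at every real place \cite[\S66]{OMeara}.

\item[E6: Zariski density.]
The holonomy group of a compact connected orientable hyperbolic \(n\)-manifold
with totally geodesic boundary is Zariski dense in \(\SO(n,1)\)
\cite[1.7.B]{GPS}.

\item[E7: Total reality.]
For \(n>3\), a pseudo-arithmetic lattice in \(\PO(n,1)\) has totally real
adjoint trace field \cite[Section~1.4]{EM}.
\end{description}

\end{document}
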